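\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{scholium}{Scholium}
\newtheorem*{note}{Note}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\EE}{\mathop{\mathbf E}\nolimits}
\newcommand{\HH}{\mathcal H}
\newcommand{\uu}{\mathfrak u}
\def\hb{{\rm H}_{\rm b}}
\def\lra{\longrightarrow}
\def\am{$(\mathrm{A})$}
\def\hm{$(\mathrm{M})$}
\begin{document}
\title[Vanishing over arbitrary fields]{Vanishing below twice the rank over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\GG$ be a simple algebraic group of rank $r$ over an arbitrary field $k$, with characteristic $2$ or $3$ excluded for some non-simply laced types. We prove that the bounded cohomology of the abstract group $\GG(k)$ vanishes in degrees less than $2r$ for all unitary representations without vectors fixed by the unipotent radicals. For split groups, the bound is attained over every field that is not algebraic over a finite field. Moore's theorem fails in this setting, and we replace it with a Zariski-generic version.
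\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is any field and $\GG$ is a connected, absolutely almost simple $k$-group of $k$-rank $r\geq1$. The group $G=\GG(k)$ carries \emph{no topology}, and its unitary representations need be neither continuous nor separable. We write $G^+$ for the subgroup generated by the $k$-points of the unipotent radicals of parabolic $k$-subgroups. It equals $G$ when $\GG$ is simply connected and quasi-split. We call the characteristic \emph{admissible} unless it is $2$ and $\GG$ has absolute type $B_n$, $C_n$ ($n\geq2$), $F_4$ or $G_2$, or it is $3$ and $\GG$ has type $G_2$.

\bigskip

Over a local field, continuous cohomology with non-trivial irreducible unitary coefficients vanishes below the rank~\cite{BW}. The bounded analogue began with the degree two theorem of Burger--Monod~\cite{BuM}. Monod proved it up to the rank for $\SL_d$~\cite{M07}, and then below twice the rank for all semisimple groups over local fields~\cite{M10}. By induction to an ambient locally compact group, this settles lattices and groups over global fields as well; see also~\cite{M24} for trivial coefficients.

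The results of~\cite{M07,M10} rest on Moore's theorem~\cite{Moore,HM}: a vector fixed by an unbounded subgroup is fixed by everything. For a field such as $\QQ(t)$ or $\FF_p(s,t)$ no ambient group is available. Nor can Moore's conclusion hold for the abstract group $G$, as one sees from the permutation representation on the cosets of a parabolic subgroup or of a torus. Beyond local and global fields, the closest results known to us are Mimura's theorems on quasi-cocycles over finitely generated rings~\cite{Mim}, which concern degree two, and the stability theorems of Kastenholz--Sroka~\cite{KS}, which concern trivial coefficients.

\medskip

This leaves two questions: \textbf{(i)}~is vanishing a consequence of local compactness, or a property of the algebraic group alone? \textbf{(ii)}~is twice the rank the true threshold? Our main result answers the first.

\begin{theorem}\label{thm:van}
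Let $k$ be any field of admissible characteristic and $V$ a unitary representation of $G$ without non-zero $G^+$-invariant vectors. Then
$$\hb^n(G,V)=0\kern1cm\text{for all \ $0\leq n\leq 2r-1$.}$$
\end{theorem}

Thus $\hb^n(\SL_d(k),V)=0$ for $n\leq 2d-3$, for every field $k$ and every unitary representation without invariant vectors. The theorem applies in particular to isotropic real, complex and $p$-adic groups made discrete.

The proof also covers $L^\infty$ coefficients. This gives an invariance theorem, in which probability measure preserving actions take the role played by lattices in~\cite{M07}.

\begin{theorem}\label{thm:inv}
Let $k$ be any field of admissible characteristic. If $G$ acts on a probability space $\Omega$ preserving the measure and $G^+$ is ergodic, then
$$\hb^n(G,\RR)\lra\hb^n\big(G,L^\infty(\Omega)\big)$$
is an isomorphism for all \ $0\leq n\leq 2r-1$.
\end{theorem}

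When $k$ is algebraic over a finite field, $G$ is amenable and its bounded cohomology vanishes in all positive degrees. For split groups this is the only case in which the range can be improved:

\begin{theorem}\label{thm:sharp}
Let $\GG$ be split and let $k$ be any field that is not algebraic over a finite field. There is a unitary representation $V$ of $G$ without non-zero $G^+$-invariant vectors such that $\hb^{2r}(G,V)\neq0$.
\end{theorem}

In rank one, our construction is a variant of the known cocycles on trees~\cite{MS}.

\medskip

Theorems~\ref{thm:van} and~\ref{thm:inv} follow from two statements. Theorem~\ref{thm:moore} says that although tori and unipotent radicals may have many fixed vectors, a \emph{given} vector is almost orthogonal to the fixed vectors of their \emph{generic} conjugates. Theorem~\ref{thm:gen} turns this kind of information into vanishing. We apply it to the join of two copies of the Tits building. The idea of using the building twice comes from~\cite{M10}; a similar doubling occurs in ordinary homology in~\cite{GKRW}. The new point is that the map into this join is chosen after the vectors are given, and in general position with respect to them.

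\begin{scholium}
Over a local field, the restriction of continuous bounded cohomology to a lattice is injective~\cite[8.6.2]{M01}, and it factors through the abstract group. Theorem~\ref{thm:van} therefore contains the unitary case of the vanishing theorems of~\cite{M07,M10} for $\SL_d(k)$.
\end{scholium}

Our argument uses Hilbert space geometry, so it does not reach the superreflexive coefficients allowed in~\cite{M07}. We also leave open the non-admissible characteristics and the computation of $\hb^n(G,\RR)$ itself.

\section{General setting}\label{sec:setting}

Let $\Gamma$ be a group and $V$ the dual of a Banach space with an isometric $\Gamma$-action. Suppose that we are given a unitary representation $\HH$ and an injective, bounded, equivariant map $V\to\HH$ which is continuous from the weak-* to the weak topology. We use it to write $\langle v,\xi\rangle$ for $v\in V$ and $\xi\in\HH$. The two examples we need are $V=\HH$ and the inclusion $L^\infty_0(\Omega)\subset L^2_0(\Omega)$ of functions of integral zero. For a subgroup $R$, let $P_R$ be the orthogonal projection onto $\HH^R$. Standard facts on bounded cohomology can be found in~\cite{Fri,M01}.

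Let $\Gamma$ act on a simplicial complex $Y$ whose simplices are ordered compatibly with faces and with the action. Let $Y_i$ be the set of $i$-simplices. Suppose that subgroups $R_y<\Gamma$ are assigned to the simplices, with $R_{\gamma y}=\gamma R_y\gamma^{-1}$, and put $P_y=P_{R_y}$. Fix $N\geq0$. A \emph{filling} is a family of equivariant linear maps
$$\phi\colon\RR[\Gamma^{i+1}]\lra\RR[Y_i]\kern1cm(0\leq i\leq N)$$
commuting with boundaries and augmentations. Norms of chains are $\ell^1$-norms. We consider two conditions.

\begin{itemize}
\item[\am] Each $R_y$ is amenable and fixes $y$. (It is then normal in the stabiliser.)

\item[\hm] There is a constant $K$ with the following property. For all finite sets $\Sigma\subset\Gamma$, $\Xi\subset\HH$ and all $\varepsilon>0$, some filling $\phi$ of norm at most $K$ satisfies $\|P_y\xi\|<\varepsilon$ whenever $\xi\in\Xi$ and $y$ is a face of a simplex occurring in $\phi(\gamma_0,\ldots,\gamma_i)$ with $\gamma_0,\ldots,\gamma_i\in\Sigma$.
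\end{itemize}

\begin{theorem}\label{thm:gen}
If \am\ and \hm\ hold, then $\hb^n(\Gamma,V)=0$ for all $0\leq n\leq N$.
\end{theorem}

We return to $G$ and let $\Delta$ be its spherical building; see~\cite{BT,AB} for the structure theory. For a vertex $x$, let $U_x$ be the group of $k$-points of the unipotent radical of the corresponding maximal parabolic. If $x'$ is opposite to $x$, the two parabolics meet in a Levi subgroup, whose centre has a one-dimensional maximal split torus. Let $H_{x,x'}\cong k^\times$ be the group of $k$-points of that torus. It fixes pointwise every apartment through $x$ and $x'$. As $U_x$ is simply transitive on the vertices opposite to $x$, the solvable group
$$R_x=H_{x,x'}\,U_x$$
depends only on $x$. It fixes every simplex containing $x$.

Suppose for the moment that $k$ is infinite and finitely generated. Put $k_0=k$ in characteristic zero. In characteristic $p$, let $k_0=k^{p^a}$ for an integer $a$ specified in Section~\ref{sec:moore}; note that $[k:k_0]<\infty$. For a quasi-projective $k$-variety $X$, we view $X(k)$ as the set of $k_0$-points of the Weil restriction, with its Zariski topology. Morphisms are continuous, open subvarieties give open subsets, and affine spaces are irreducible. The set of simplices of a given type is covered by big cells, which are affine spaces and meet pairwise. Hence it is irreducible, and so are finite products of such sets. The non-empty open subsets of an irreducible space generate a filter, which we call \emph{generic}. Limits over vertices of a given type are taken along this filter.

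\begin{theorem}\label{thm:moore}
Let $k$ be infinite, finitely generated and of admissible characteristic. Let $\xi$ be a vector in a unitary representation of $G$.

\smallskip\noindent
(i) For every vertex $x$, we have $\lim_{x'}P_{H_{x,x'}}\xi=P_{R_x}\xi$ in norm, where $x'$ ranges over the vertices opposite to $x$.

\smallskip\noindent
(ii) For each type of vertices, $\limsup_x\|P_{R_x}\xi\|\leq\|P_{G^+}\xi\|$.
\end{theorem}

We also need the Solomon--Tits theorem in a bounded form (compare~\cite{M10,KS}). Let $k$ be arbitrary again. For $0\leq i\leq r$, let $A_i$ be the real vector space spanned by the simplices of $\Delta$ with $i$ vertices, ordered by type. Thus $A=\bigoplus A_i$ is the augmented chain complex.

\begin{lemma}\label{lem:ST}
There are bounded maps $h_C\colon A_i\to A_{i+1}$, indexed by the chambers $C$, with $h_{gC}=gh_Cg^{-1}$ and the following properties.

The map $e_C=1-\partial h_C-h_C\partial$ vanishes on $A_i$ for $i<r$. It sends a chamber opposite to $C$ to a fundamental cycle of the apartment they span, and every other chamber to zero. Both $h_C\sigma$ and $e_C\sigma$ are supported in the convex hull of $C$ and $\sigma$.
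\end{lemma}

\begin{proof}
Fix an apartment containing $C$ and a simplex $\sigma$ in it. Unless $\sigma$ is the chamber opposite to $C$, the hull of $C$ and $\sigma$ lies in a half-apartment and is contractible. These hulls increase with $\sigma$. The acyclic carrier lemma thus defines $h_C$ on the apartment in degrees $i<r$, and we put $h_C=0$ on $A_r$.

The apartment is a strict fundamental domain for the stabiliser of $C$, and an element fixing $C$ and $\sigma$ fixes their hull. So $h_C$ extends equivariantly, and it is bounded because there are finitely many orbits. For a chamber $\sigma$, the chain $e_C\sigma$ is a top-dimensional cycle in the hull. If $\sigma$ is opposite to $C$, it occurs in that cycle with coefficient one. This gives the description of $e_C$.
\end{proof}

\begin{example}\label{ex:join}
Let $Y=\Delta*\Delta$. Its simplices are the pairs $y=(\sigma,\tau)$ of simplices of $\Delta$, not both empty. We list the vertices of $\sigma$ before those of $\tau$. If $x$ is the first vertex of $y$, let $R_y$ be the stabiliser of $y$ in $R_x$. Then \am\ holds.

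The augmented chain complex of $Y$ is $A\otimes A$. For $a\in A_i$ and $b\in A$, set
$$h_{C,C'}(a\otimes b)=h_Ca\otimes b+(-1)^i\,e_Ca\otimes h_{C'}b.$$
Then
\begin{equation}\label{eq:hom}
\partial h_{C,C'}+h_{C,C'}\partial=1-e_C\otimes e_{C'},
\end{equation}
and the right hand side is the identity in degrees less than $2r$. Take $N=2r-1$. Any two sequences of chambers $C_0,\ldots,C_N$ and $C'_0,\ldots,C'_N$ determine a filling by the recursion
\begin{equation}\label{eq:fill}
\phi(\gamma_0,\ldots,\gamma_i)=h_{\gamma_0C_i,\gamma_0C'_i}\ \phi\,\partial(\gamma_0,\ldots,\gamma_i),
\end{equation}
starting from the identity of $\RR=A_0\otimes A_0$. Its norm is bounded independently of the chambers.
\end{example}

\begin{lemma}\label{lem:M}
Suppose that the characteristic is admissible, that $k$ is not algebraic over a finite field, and that $\HH^{G^+}=0$. Then Example~\ref{ex:join} satisfies \hm.
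\end{lemma}

\begin{proof}
Let $\Sigma$, $\Xi$ and $\varepsilon$ be given. Choose an infinite finitely generated subfield $k'$ over which $\GG$ and a maximal $k$-split torus are defined, the torus is split, and $\Sigma$ is rational. The groups $\GG(k')^+$ exhaust $G^+$. After enlarging $k'$, we may thus assume $\|P_{\GG(k')^+}\xi\|<\varepsilon$ on $\Xi$. The building over $k'$ is a sub-building of $\Delta$ with the same Weyl group. If the chambers in~\eqref{eq:fill} belong to it, so do all simplices arising from $\Sigma$. Passing to $k'$ only makes the groups $R_y$ smaller. We may therefore assume that $k$ is infinite and finitely generated, and that $\|P_{G^+}\xi\|<\varepsilon$ on $\Xi$.

Call a morphism from an open subvariety of a product of flag varieties to a flag variety \emph{spread} if every non-empty open set of $k$-points has non-empty preimage. We claim that, for fixed $\gamma_0,\ldots,\gamma_i$ and for generic chambers,
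\begin{equation}\label{eq:spread}
\phi(\gamma_0,\ldots,\gamma_i)=\sum_\alpha n_\alpha\ \sigma_\alpha(C_0,\ldots,C_i)\otimes\tau_\alpha(C'_0,\ldots,C'_i),
\end{equation}
a fixed finite sum in which all $\sigma_\alpha$ and $\tau_\alpha$ are spread. Here the empty simplex corresponds to the one-point flag variety.

We argue by induction on $i$. Consider the pairs $(\sigma,C)$ in which $\sigma$ has a given type and is opposite to a face of $C$. They are the $k$-points of an open $\GG$-orbit, and $G$ is transitive on them. On this orbit, $h_C\sigma$ and $e_C\sigma$ are fixed linear combinations of simplices $f(\sigma,C)$. Each $f$ is an equivariant morphism, because the stabiliser of the pair fixes its hull. Let $O$ be a non-empty open subset of the target of $f$. Then $f^{-1}(O)$ is open, and non-empty by equivariance. So it has a non-empty open slice over some chamber $C$. If $\sigma(C_0,\ldots,C_{i-1})$ is spread, it takes a value in that slice. Hence $f\big(\sigma(C_0,\ldots,C_{i-1}),\gamma_0C_i\big)$ is spread. The same applies to the second factor, and the claim follows from~\eqref{eq:fill}.

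Only finitely many sums~\eqref{eq:spread} arise from $\Sigma$. By Theorem~\ref{thm:moore}(ii) we can fix generic $C_0,\ldots,C_N$ such that $\|P_{R_x}\xi\|<\varepsilon$ for all $\xi\in\Xi$ and all vertices $x$ of all $\sigma_\alpha$.

Let $x$ be one of these vertices. By Theorem~\ref{thm:moore}(i), there is a non-empty open set $O$ of vertices $x'$ opposite to $x$ with $\|P_{H_{x,x'}}\xi\|<\varepsilon$ on $\Xi$. A generic simplex $\tau$ of any given type lies in a chamber having a vertex $x'\in O$. Indeed, start with one such pair $(\tau,x')$ and move it by the unipotent radical of a parabolic opposite to $\tau$. This parametrises an open set of simplices, and $x'$ generically stays in $O$. For such $\tau$, the group $H_{x,x'}$ fixes $\tau$, since $x$ and that chamber lie in a common apartment.

Now choose $C'_0,\ldots,C'_N$ generically. We may arrange that every $\tau_\alpha$ has this property for each of the finitely many $x$, and that $\|P_{R_{x''}}\xi\|<\varepsilon$ for all $\xi\in\Xi$ and all vertices $x''$ of $\tau_\alpha$. Let $y$ be a face of $(\sigma_\alpha,\tau_\alpha)$. If its first vertex $x$ is in $\sigma_\alpha$, then $R_y\supset H_{x,x'}$ for some $x'\in O$. Otherwise $R_y=R_{x''}$ for a vertex $x''$ of $\tau_\alpha$. In both cases $\|P_y\xi\|<\varepsilon$.
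\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:van} and~\ref{thm:inv}]
If $k$ is algebraic over a finite field, then $G$ is locally finite and both statements are clear. Otherwise, Lemma~\ref{lem:M} and Theorem~\ref{thm:gen} apply. For Theorem~\ref{thm:van} take $V=\HH$. For Theorem~\ref{thm:inv} write $L^\infty(\Omega)=\RR\oplus L^\infty_0(\Omega)$ and take $V=L^\infty_0(\Omega)$, $\HH=L^2_0(\Omega)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:gen}}

Consider the double complex $L^{i,j}=\ell^\infty(Y_i\times\Gamma^{j+1},V)^\Gamma$. Let $\delta$ be the simplicial coboundary and $d$ the homogeneous differential on $\Gamma^{j+1}$ multiplied by $(-1)^i$. The total differential is $D=\delta+d$. Call $f\in L^{i,j}$ \emph{negligible} if there is a constant $K_f$ such that
$$\big|\langle f(y;\gamma_0,\ldots,\gamma_j),\xi\rangle\big|\leq K_f\max_{y'\subseteq y}\|P_{y'}\xi\|$$
for all arguments and all $\xi\in\HH$; the maximum is over the non-empty faces. Negligible cochains form a subcomplex for both differentials.

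\begin{lemma}\label{lem:kappa}
There are linear maps $\kappa\colon L^{i,j}\to L^{i,j-1}$ and $\pi\colon L^{i,j}\to L^{i,j}$ with $d\kappa+\kappa d=\pi-1$, such that $\kappa$ preserves negligible cochains and every $\pi f$ is negligible.
\end{lemma}

\begin{proof}
The stabiliser of a pair $(y,R_y\gamma)$ is the amenable group $R_y$. We can therefore choose, equivariantly, a mean on the coset $R_y\gamma$ for each such pair. Write $\bar\gamma$ for a variable which is averaged with this mean, in the weak-* sense. Iterated means are always taken in the order of the indices. Set
\begin{align*}
\pi f(y;\gamma_0,\ldots,\gamma_j)&=f(y;\bar\gamma_0,\ldots,\bar\gamma_j),\\
\kappa f(y;\gamma_0,\ldots,\gamma_{j-1})&=\sum_{l=0}^{j-1}(-1)^{i+l}f(y;\gamma_0,\ldots,\gamma_l,\bar\gamma_l,\ldots,\bar\gamma_{j-1}).
\end{align*}
The usual prism computation gives the identity. Averaging preserves the inequality defining negligibility. Finally, $\pi f(y;\cdot)$ is equivariant and depends only on the cosets $R_y\gamma_l$. So its values are fixed by $R_y$, and $\langle\pi f(y;\cdot),\xi\rangle=\langle\pi f(y;\cdot),P_y\xi\rangle$.
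\end{proof}

\begin{lemma}\label{lem:zigzag}
Every cocycle $c$ of the total complex can be written $c=Db+e$ with $e$ negligible.
\end{lemma}

\begin{proof}
The chain map $\Psi=1+D\kappa+\kappa D=\pi+\delta\kappa+\kappa\delta$ is homotopic to the identity and preserves negligible cochains. Modulo those, it raises $i$ by one. If $c$ has degree $n$, then $e=\Psi^{n+1}c$ is thus negligible and cohomologous to $c$.
\end{proof}

Let now $c\in\ell^\infty(\Gamma^{n+1},V)^\Gamma$ be a cocycle with $n\leq N$. View it as an element of $L^{0,n}$ which does not depend on the vertex, and write $c=Db+e$. A filling $\phi$ defines a map from the total complex to the homogeneous complex of $\Gamma$ by the Alexander--Whitney formula
$$\Phi f(\gamma_0,\ldots,\gamma_n)=\sum_{i=0}^n f^{i,n-i}\big(\phi(\gamma_0,\ldots,\gamma_i);\gamma_i,\ldots,\gamma_n\big).$$
It is a chain map up to degree $N$, and $\Phi c=c$. Hence $c=d\Phi b+\Phi e$.

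Let $\phi$ run through the net of fillings provided by \hm. The cochains $\Phi b$ are uniformly bounded, so a subnet converges pointwise in the weak-* topology to a bounded equivariant cochain $b'$. Since $e$ is negligible, $\langle\Phi e(\gamma_0,\ldots,\gamma_n),\xi\rangle$ tends to zero for all $\gamma_0,\ldots,\gamma_n$ and all $\xi$. As $V\to\HH$ is injective, we obtain $c=db'$.\qed

\section{Proof of Theorem~\ref{thm:moore}}\label{sec:moore}

Fix opposite vertices $x,x'_0$. Write $U=U_x$, $H=H_{x,x'_0}$ and $R=HU$. The vertex $x$ corresponds to a simple relative root $\alpha$. We have $H=\lambda(k^\times)$ for a cocharacter $\lambda$ with $m=\langle\alpha,\lambda\rangle>0$ which is orthogonal to the other simple roots. In characteristic $p$, let $k_1=k^{p^b}$, where $p^b$ is the largest power of $p$ dividing $m$. In characteristic zero let $k_1=k$. The field $k_0$ of Section~\ref{sec:setting} is chosen to lie in $k_1$ for every type of vertex.

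Call the coefficient of $\alpha$ in a root its \emph{level}. The roots of level at least $j$ define a normal subgroup $U_j$ of $R$. The quotient $\uu_j=U_j/U_{j+1}$ is a $k$-vector space on which $\lambda(s)$ acts by $s^{mj}$. By the commutator formula, $[U_i,U_j]\subset U_{i+j}$, and the induced map $\uu_i\times\uu_j\to\uu_{i+j}$ is the Lie bracket.

Every absolute root of level $j\geq2$ is the sum of a root of level $j-1$ and a root of level one. In admissible characteristic the corresponding structure constant is non-zero. Consequently
\begin{equation}\label{eq:gen}
\text{the brackets $[\cdots[X_1,X_2],\ldots,X_j]$ with $X_i\in\uu_1$ generate $\uu_j$ additively.}
\end{equation}
This is our only use of admissibility.

Since $k$ is countable and its affine group is amenable, there are finite sets $F_n\subset k^\times$ which form a F\o lner sequence for both addition and multiplication~\cite{BeM}. We write $\EE$ for averages over finite sets.

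\begin{lemma}\label{lem:weyl}
If $\chi$ is a non-trivial character of the additive group $k_1$, then $\EE_{s\in F_n}\chi(s^m)\to0$.
\end{lemma}

\begin{note}
Equidistribution statements of this kind go back to Weyl; see~\cite{BLM} for countable fields. We include a proof because $m$ may exceed the characteristic.
\end{note}

\begin{proof}
In characteristic zero, the averages of $\chi(f(s))$ tend to zero for every non-constant polynomial $f$. This is clear in degree one, and follows in general from van der Corput's lemma by induction on the degree. Suppose that the characteristic is $p$. Composing $\chi$ with a power of Frobenius, we may assume $p\nmid m$ and $k_1=k$.

The additive group $k_2$ generated by the $m$-th powers is an infinite ring. It is a field because $c^{-1}=c^{m-1}(c^{-1})^m$. By Vandermonde, the $k_2$-span of the polynomials $(t+c)^m$ with $c\in k_2$ contains $mt$, hence $t$. Expanding the coefficients of such an identity, we find $l$ such that every $a\in k$ is a sum of at most $l$ terms $\pm c^m$.

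Let $\nu\geq1$ be the largest integer for which the iterated difference
$$M(h_1,\ldots,h_\nu)=\Delta_{h_1}\cdots\Delta_{h_\nu}t^m$$
is a non-zero polynomial. It does not involve $t$, and its degree is $m$.

Suppose that the averages converge to some $\mu\neq0$ along a subsequence. Let $E$ be a finite additive subgroup of $k$ and write $a=\sum\pm c_i^m$ as above, with $c_i\neq0$. By multiplicative invariance, the average of $\chi\big(\sum\pm(c_is_i)^m\big)$ over independent $s_i\in F_n$ has a limit of modulus at least $|\mu|^l$ along the subsequence. By additive invariance, this limit is unchanged if we add the same $t\in E$ to all $s_i$. So there are $s_i$ with
$$\Big|\EE_{t\in E}\,\chi\Big(\sum\pm c_i^m(s_i+t)^m\Big)\Big|\geq|\mu|^l/2.$$
Applying Cauchy--Schwarz $\nu$ times in $t$ gives
$$\EE_{h\in E^\nu}\,\chi\big(aM(h)\big)\geq\big(|\mu|^l/2\big)^{2^\nu}\kern1cm\text{for all $a\in k$.}$$
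Average this over $a\in F_n$ and let $n\to\infty$. The left hand side tends to the proportion of zeros of $M$ in $E^\nu$, which is at most $m/|E|$. This is absurd for large $E$.
\end{proof}

Let $\HH$ be the given representation. The spaces $\HH_j=\HH^{U_{j+1}}\ominus\HH^{U_j}$ are $R$-invariant, and $\HH=\HH^U\oplus\bigoplus_j\HH_j$. The group $\uu_j$ acts on $\HH_j$ without invariant vectors and commutes there with $U$. For $z\in\uu_j$, the subgroup $k_1z$ is normalised by $H$. Hence the projection $P_{k_1z}$ of $\HH_j$ commutes with $R$.

\begin{lemma}\label{lem:block}
Let $w_1,\ldots,w_j\in U$ have images $X_i\in\uu_1$, and put $z=[\cdots[X_1,X_2],\ldots,X_j]$. On $\HH_j$, the operator $T=P_Hw_1P_Hw_2\cdots P_Hw_jP_H$ satisfies $T=TP_{k_1z}$.
\end{lemma}

\begin{proof}
We must show that $Tv=0$ for every unit vector $v\in\HH_j$ with $P_{k_1z}v=0$. We may assume that $v$ is fixed by $H$. Put $w_i(s)=\lambda(s)w_i\lambda(s)^{-1}$ and $W_i=\EE_{s\in F_{n_i}}w_i(s)$. By the mean ergodic theorem, $W_iP_H$ converges strongly to $P_Hw_iP_H$. Therefore $Tv$ is the limit of $W_1\cdots W_jv$ as all $n_i\to\infty$.

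Write $b^w=w^{-1}bw$. For independent $s_i,s'_i\in F_{n_i}$, define
$$b_1=w_1(s'_1)^{-1}w_1(s_1),\kern1cm b_i=\big(b_{i-1}^{\,w_i(s'_i)}\big)^{-1}\,b_{i-1}^{\,w_i(s_i)}.$$
Then $b_i\in U_i$, and the image of $b_j$ in $\uu_j$ is $\pm\prod_{i}(s_i^m-s_i'^m)\,z$. Let $g_i=w_{i+1}(s_{i+1})\cdots w_j(s_j)$, with $g_j=1$. Moving the average over $s_{i+1},\ldots,s_j$ outside the norm and expanding the square, we obtain
\begin{align*}
\|W_1\cdots W_jv\|^2&\leq\EE_{s_1,s'_1}\big\langle\EE_{s_2,\ldots,s_j}b_1^{\,g_1}v,v\big\rangle,\\
\big\|\EE_{s_i,\ldots,s_j}b_{i-1}^{\,g_{i-1}}v\big\|^2&\leq\EE_{s_i,s'_i}\big\langle\EE_{s_{i+1},\ldots,s_j}b_i^{\,g_i}v,v\big\rangle\kern1cm(2\leq i\leq j).
\end{align*}
Combining these inequalities by convexity gives
$$\|W_1\cdots W_jv\|^{2^j}\leq\EE\,\langle b_jv,v\rangle=\EE_c\int\big|\EE_{s\in F_{n_j}}\chi(cs^m)\big|^2\,d\omega(\chi).$$
Here $c=\pm\prod_{i<j}(s_i^m-s_i'^m)\in k_1$, and $\omega$ is the spectral measure of $v$ for the group $k_1z\cong k_1$. It gives no mass to the trivial character. For $c\neq0$, the integral tends to zero as $n_j\to\infty$, by Lemma~\ref{lem:weyl} and dominated convergence. The probability that $c=0$ is at most $\sum_{i<j}m/|F_{n_i}|$, which also tends to zero.
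\end{proof}

\begin{proof}[Proof of (i)]
The vertices opposite to $x$ are the $ux'_0$ with $u\in U$, and the projection associated to $ux'_0$ is $Q_u=uP_Hu^{-1}$. On $\HH^U$ we have $Q_u=P_R$. It remains to show that $Q_u\to0$ strongly on each $\HH_j$. As the $Q_u$ are projections, it is enough to prove that their weak limit $Q$ along any ultrafilter refining the generic filter vanishes.

Let $l=\dim_{k_0}\uu_j$ and $t=lj$. Setting $w_i=u_{i-1}^{-1}u_i$, we have
$$Q_{u_0}Q_{u_1}\cdots Q_{u_t}=u_0\,T_1\cdots T_l\,u_t^{-1},$$
where $T_a$ is the operator of Lemma~\ref{lem:block} for the $a$-th block of $j$ consecutive elements $w_i$. Let $z_a\in\uu_j$ be the corresponding bracket. If $z_1,\ldots,z_l$ is a $k_0$-basis of $\uu_j$, then
$$T_1\cdots T_l=T_1\cdots T_l\,P_{k_1z_1}\cdots P_{k_1z_l}=T_1\cdots T_l\,P_{\uu_j}=0.$$
Being a basis is an open condition on $(u_0,\ldots,u_t)$, and it can be satisfied by~\eqref{eq:gen}. A non-empty open subset of a product has non-empty open slices over generic points. We can thus take the limit in $u_t$, then in $u_{t-1}$, and so on, and we find $Q^{t+1}=0$. Since $Q$ is self-adjoint, $Q=0$.
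\end{proof}

\begin{proof}[Proof of (ii)]
Let $x$ range over the vertices of one type and $x'$ over those of the opposite type. Abbreviate $P_x=P_{R_x}$. Since $H_{x,x'}\subset R_{x'}$, part~(i) shows that for every $x$ and every vector $\eta$,
\begin{equation}\label{eq:key}
\lim_{x'}\|P_{x'}\eta-P_{x'}P_x\eta\|=0,\kern.6cm\text{hence}\kern.6cm\limsup_{x'}\|P_{x'}\eta\|\leq\|P_x\eta\|.
\end{equation}
The same holds with the two types exchanged. It follows that $\inf_x\|P_x\xi\|$ and $\inf_{x'}\|P_{x'}\xi\|$ are the same number $a$, and that $\|P_{x'}\xi\|\to a$.

Given $\varepsilon>0$, choose $x$ with $\|P_x\xi\|^2\leq a^2+\varepsilon^2$. By~\eqref{eq:key},
$$\lim_{x'}\|P_x\xi-P_{x'}\xi\|^2=\lim_{x'}\|P_x\xi-P_{x'}P_x\xi\|^2=\|P_x\xi\|^2-a^2\leq\varepsilon^2.$$
Thus $P_{x'}\xi$ is Cauchy. Its limit $w$ has norm $a$ and satisfies $P_{x'}w\to w$. Applying~\eqref{eq:key} to $\eta=w$ gives $\|w\|\leq\|P_xw\|$ for \emph{every} $x$. So $w$ is fixed by all the groups $R_x$. These generate a non-central normal subgroup of $G$, which contains $G^+$ by Tits' simplicity theorem~\cite{Tits}. Finally
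$$a^2=\lim_{x'}\langle P_{x'}\xi,w\rangle=\lim_{x'}\langle\xi,P_{x'}w\rangle=\langle\xi,w\rangle=\langle P_{G^+}\xi,w\rangle,$$
whence $a\leq\|P_{G^+}\xi\|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

We keep the notation of Example~\ref{ex:join}. Let $\mathrm{St}\subset A_r$ be the space of cycles, with the $\ell^1$-norm. Write $[B]\in\mathrm{St}$ for a fundamental cycle of an apartment $B$.

\begin{lemma}\label{lem:top}
Let $V$ be a unitary representation of $G$ in which no $R_y$ has a non-zero fixed vector. Then $\hb^{2r}(G,V)$ is isomorphic to the space of equivariant linear maps $\mathrm{St}\otimes\mathrm{St}\to V$ which are uniformly bounded on the elements $[B]\otimes[B']$.
\end{lemma}

\begin{proof}
The map $e_C\otimes e_C$ is a bounded projection onto $\mathrm{St}\otimes\mathrm{St}$. It sends each basis vector to zero or to some $\pm[B]\otimes[B']$. So the boundedness condition describes exactly the space $\mathcal B$ of bounded linear maps $\mathrm{St}\otimes\mathrm{St}\to V$. By~\eqref{eq:hom}, the sequence
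$$0\lra V\lra\ell^\infty(Y_0,V)\lra\cdots\lra\ell^\infty(Y_{2r-1},V)\lra\mathcal B\lra0$$
is exact. The bounded cohomology of $G$ in $\ell^\infty(Y_i,V)$ is a finite product of groups $\hb^\bullet(G_y,V)$, where $G_y$ is the stabiliser of $y$. These vanish in all degrees, because $R_y$ is amenable and normal in $G_y$ and $V^{R_y}=0$. Dimension shifting gives $\hb^{2r}(G,V)\cong\mathcal B^G$.
\end{proof}

As $k$ is not algebraic over a finite field, it has a non-trivial real-valued valuation. Let $\mathcal X$ be the associated Bruhat--Tits building of the split group $\GG$; the valuation need be neither discrete nor complete. Let $\mathcal X_0$ be the $G$-orbit of the standard special point. We use the following facts~\cite{BrT,Par}.

Each apartment $B$ of $\Delta$ bounds a flat $\mathcal F_B\subset\mathcal X$. The intersection of two flats is a polyhedron defined by at most one inequality for each root. For $z\in\mathcal X_0$, the germs of sectors at $z$ form a building $\Delta_z$, isomorphic to that of $\GG$ over the residue field. Taking germs defines a type-preserving simplicial map $\rho_z\colon\Delta\to\Delta_z$. If $z\in\mathcal F_B$, then $\rho_z$ maps $B$ isomorphically onto an apartment, and all apartments of $\Delta_z$ arise in this way. If two chambers have opposite images, then they are opposite and $z$ lies on the flat they determine.

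It follows that
\begin{equation}\label{eq:off}
\rho_z[B]=0\kern1cm\text{whenever $z\notin\mathcal F_B$.}
\end{equation}
Indeed, by Lemma~\ref{lem:ST} a non-zero top-dimensional cycle of $\Delta_z$ contains a chamber opposite to any given chamber. In particular it contains two opposite chambers.

\medskip

Let $V_z$ be the $\ell^2$-space on the ordered pairs of opposite chambers of $\Delta_z$, and let $V$ be the Hilbert sum of the $V_z$ over $z\in\mathcal X_0$. Each $R_y$ contains a conjugate of some $H_{x,x'}$, and hence an element translating a flat non-trivially. Such an element has no finite orbit in $\mathcal X_0$. So Lemma~\ref{lem:top} applies to $V$. Likewise $V^{G^+}=0$.

A pair of opposite chambers $(C,-C)$ amounts to an apartment $S$ of $\Delta_z$ together with a chamber $C$ in it. Accordingly $V_z=\bigoplus_SV_S$. Given opposite vertices $x,x'$ of $S$ and a chamber $D\ni x$ of $S$, the \emph{lune} $\ell(D)$ is the set of chambers of $S$ whose projection to $x$ is $D$. It is the convex hull of $D$ and $x'$. As a cone in $\RR^r$, it is invariant under translations along the line through $x$ and $x'$. Let $\Theta_z$ be the orthogonal projection of $V_z$ whose kernel is the closed span of the vectors $\sum_{C\in\ell}\delta_{(C,-C)}$, where $\ell$ ranges over all lunes of all apartments. It preserves each $V_S$.

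We have $\Theta_z\delta_{(C,-C)}\neq0$. Otherwise the indicator function of the cone $C$ would be a linear combination of indicator functions of lunes, almost everywhere. It would then be killed, as a distribution, by a product of directional derivatives. This is impossible, since its Laplace transform is non-zero on the open dual cone, and differentiation multiplies that transform by a non-zero polynomial. (This is the familiar argument showing that a pointed cone is non-zero modulo cones containing lines.)

Define $\Lambda_z\colon A_r\otimes A_r\to V_z$ by sending $C\otimes C'$ to $\Theta_z\delta_{(\rho_zC,\rho_zC')}$ if the two images are opposite, and to zero otherwise. The family $(\Lambda_z)$ is equivariant.

\begin{lemma}\label{lem:extreme}
We have $\Lambda_z([B]\otimes[B'])=0$ unless $z$ is an extreme point of $\mathcal F_B\cap\mathcal F_{B'}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:off} we may assume that $z$ lies in the intersection. If it is not extreme, it is interior to a face of positive dimension. That face is parallel to an intersection of root hyperplanes, so it contains a segment through $z$ in the direction of a vertex. Hence the apartments $\rho_zB$ and $\rho_zB'$ share two opposite vertices $x,x'$.

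Cut both apartments into lunes with respect to $x,x'$, and consider one lune $\ell(D)$ of the first and one lune $\ell(D')$ of the second. The apartments through $x$ and $x'$ correspond bijectively to the apartments of the link of $x$. So both lunes lie in a common apartment $S$. Unless $D$ and $D'$ are opposite in the link, no chamber of $\ell(D)$ is opposite to a chamber of $\ell(D')$. If they are, then $\ell(D')=-\ell(D)$ in $S$. The product of the signs of $C$ and $-C$ in $[S]$ does not depend on $C$. The two lunes thus contribute $\pm\Theta_z\sum_{C\in\ell(D)}\delta_{(C,-C)}=0$.
\end{proof}

The number of extreme points is bounded in terms of the root system, and each contributes a vector of norm at most $|W|^2$, where $W$ is the Weyl group. Therefore $\Lambda=(\Lambda_z)$ is an equivariant map $\mathrm{St}\otimes\mathrm{St}\to V$, uniformly bounded on the elements $[B]\otimes[B']$.

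It remains to see that $\Lambda\neq0$. Fix $z$, an apartment $S$ of $\Delta_z$ and a chamber $C$ of $S$. Over the residue field, take a unipotent element $u$ fixing $C$ whose component in every simple root group is non-trivial. It moves all the chambers of $S$ adjacent to $C$. By convexity, $C$ is the only chamber common to $S$ and $uS$. Choose flats through $z$ with $\rho_zB=uS$ and $\rho_zB'=S$. The component of $\Lambda_z([B]\otimes[B'])$ in $V_S$ is then $\pm\Theta_z\delta_{(C,-C)}\neq0$. By Lemma~\ref{lem:top}, $\hb^{2r}(G,V)\neq0$.\qed

\end{document}
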